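\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,mathrsfs,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\Ss}{\mathscr{S}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\BMO}{\mathrm{BMO}_{W,U}}
\newcommand{\Hone}{H^1_{W,U}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}

\begin{document}

\title[Strong factorization and commutators]{Strong factorization of H${}^1$ and commutators in the two matrix weighted setting}
\author{Claude}
\date{Autonomous unpublished manuscript}

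\begin{abstract}
Coifman, Rochberg and Weiss wrote every function in $H^1(\Rd)$ as an infinite sum of terms $gR_jh+hR_jg$. We prove that the infinite sum is unnecessary: every $f\in H^1(\Rd)$ equals $\sum_{j=1}^d(gR_jh_j+h_jR_jg)$ for a single $g\in L^p$ and a single vector field $h\in L^{p'}$. The same holds for every system of smooth real homogeneous singular integrals that characterizes $H^1$, and for the Hardy space attached to any two matrix A${}_p$ weights, $1<p<\infty$. The main step is a commutator lower bound in which one test function serves all symbols and infinitely many cubes at once.
\end{abstract}

\maketitle

\section{Introduction}

Let $H^1(\Rd)$ be the real Hardy space and let $R_1,\dots,R_d$ be the Riesz transforms. When $d=1$, F.~Riesz's factorization of analytic functions shows that every real $f\in H^1$ equals $gR_1h+hR_1g$ for some $g,h\in L^2$. For $d\ge2$, Coifman, Rochberg and Weiss \cite{CRW} found a substitute, the \emph{weak} factorization
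\begin{equation}\label{weak}
f=\sum_{i=1}^\infty\sum_{j=1}^d\big(g_{ij}R_jh_{ij}+h_{ij}R_jg_{ij}\big),\qquad \sum_{i,j}\|g_{ij}\|_2\|h_{ij}\|_2\lesssim\|f\|_{H^1}.
\end{equation}
Under H${}^1$-BMO duality, \eqref{weak} corresponds to their characterization of BMO by the commutators $[b,R_j]$. That characterization was extended to two weights in \cite{B,HLW} and to two matrix weights by Isralowitz \cite{I}, who also proved a dyadic H${}^1$-BMO duality theorem for $p=2$. See \cite{IPT,LLSW} for more general kernels.

Duality only identifies the closed convex hull of the products, so it says nothing about how many are needed. The constructive arguments of \cite{U1,Hy} also end with infinite series. Moreover, two close relatives of \eqref{weak} cannot be reduced to one product. This was shown by Gowda \cite{Go} for the holomorphic Hardy space of the ball, and in the recent preprint \cite{Jac} for the Jacobian problem of \cite{CLMS} (see also \cite{Li}). Our first result is that for \eqref{weak} itself the reduction is possible.

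\begin{thm}\label{Riesz}
Let $d\geq 2$ and $1<p<\infty$. For every $f\in H^1(\Rd)$ there are a real $g\in L^p(\Rd)$ and $h\in L^{p'}(\Rd;\C^d)$ such that
\[
f=\sum_{j=1}^d\big(gR_jh_j+h_jR_jg\big),\qquad \|g\|_p\|h\|_{p'}\lesssim\|f\|_{H^1}.
\]
\end{thm}

Thus every weak${}^*$ continuous functional on BMO is a single matrix coefficient $b\mapsto\langle[b,R]g,h\rangle$ of the commutator with the vector Riesz transform. If $h$ is required to be divergence free and $d=p=2$, the right side is a Jacobian, and the statement becomes false by \cite{Jac}.

We prove Theorem \ref{Riesz} in the setting of \cite{I}. Let $U,W$ be $n\times n$ matrix A${}_p$ weights. For matrix valued $G$ put $\|G\|_{L^p(U)}=\|U^{1/p}G\|_p$, so that the dual of $L^p(W)$ is $L^{p'}(W^{1-p'})$. Write $m_I$ for the average over a cube $I$. Let $\U_I,\W_I$ be reducing operators, that is, positive matrices with $|\U_Ie|^p\approx m_I|U^{1/p}e|^p$ and $|\W_Ie|^p\approx m_I|W^{1/p}e|^p$. By the reverse H\"older inequality \cite{G} there is $\epsilon>0$ with
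\begin{equation}\label{RH}
m_I\|U^{1/p}\U_I^{-1}\|^{p+\epsilon}+m_I\|W^{-1/p}\W_I\|^{p'+\epsilon}\lesssim1 .
\end{equation}
Fix $1<r<\min(p,2)$ so close to $1$ that the number $q>p'$ defined by $\frac1q=\frac1r-\frac1p$ is less than $p'+\epsilon$. The two matrix weighted BMO space is given by
\[
\|B\|_{\BMO}=\sup_I m_I\|\W_I(B-m_IB)\U_I^{-1}\|.
\]
An \emph{atom} on $I$ is an $n\times n$ matrix function $a$ supported in $I$ with $\int a=0$ and $m_I\|\W_I^{-1}a\,\U_I\|^{r'}\le1$. Let $\Hone$ consist of the sums $\Phi=\sum\lambda_ia_i$, where $a_i$ is an atom on $I_i$ and $\lambda_i\ge0$, normed by $\inf\sum\lambda_i|I_i|<\infty$. By \eqref{RH} these sums converge in the norm $\|W^{-1/p}\Phi U^{1/p}\|_1$. For $n=1$ and $U=W=1$ this is $H^1(\Rd)$.

Finally, let $T=(T_1,\dots,T_M)$ be a Fourier multiplier whose symbol $\m:\Rd\setminus\{0\}\to\C^M$ is smooth and homogeneous of degree zero, and satisfies
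\begin{equation}\label{Uch}
\m(-\xi)=\overline{\m(\xi)}\ne\m(\xi)\qquad\text{for all }\xi\neq0.
\end{equation}
The equality says that the kernels are real. By the theorems of Janson \cite{J} and Uchiyama \cite{U2}, the inequality says exactly that $H^1=\{f\in L^1:Tf\in L^1\}$. The main result of the paper is the following.

\begin{thm}\label{Main}
Let $d\ge2$ and $1<p<\infty$, let $U,W$ be matrix A${}_p$ weights, and let $T$ satisfy \eqref{Uch}. Then $\Phi\in\Hone$ if and only if
\[
\Phi=\Pi(G,H):=\sum_{l=1}^M\big(H_l(T_lG)^*-(T_l^*H_l)G^*\big)
\]
for some $n\times n$ matrix functions $G\in L^p(U)$ and $H_l\in L^{p'}(W^{1-p'})$. Furthermore, $\|\Phi\|_{\Hone}\approx\inf\|G\|_{L^p(U)}\|H\|_{L^{p'}(W^{1-p'})}$.
\end{thm}

The factor $G$ plays the role of an outer function. It comes from the next theorem.

\begin{thm}\label{Test}
Under the same hypotheses, let $I_i$ be cubes and let $\lambda_i\ge0$ satisfy $\sum\lambda_i|I_i|=1$. Then there is $G$ with $\|G\|_{L^p(U)}\lesssim1$, real if $n=1$, such that for every $B\in\BMO$,
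\[
\sum_i\lambda_i\int_{I_i}\|\W_{I_i}(B-m_{I_i}B)\U_{I_i}^{-1}\|^r\lesssim\|[B,T]G\|_{L^p(W)}^r .
\]
\end{thm}

The usual lower bounds, as in \cite{CRW,I,IPT,Hy}, treat one cube at a time and take a supremum over test functions. The point of Theorem \ref{Test} is that $G$ does not depend on $B$ and handles all the cubes simultaneously.

Let us comment on the proof. For fixed $g$, the map $b\mapsto[b,T]g$ is an operator of order zero with symbol $Tg-\m(\xi)g$. By \eqref{Uch} it is elliptic wherever $g$ is real and $(g,Tg)\neq0$. In Section 2 we construct a real $g$ on a cube for which this operator is elliptic off a thin set, detects the gradient of $b$, and has very small tails. In Section 3 we choose cubes and matrix amplitudes for copies of $g$, so that the thin set of each copy is covered by stronger copies. This builds on the stopping time of \cite{IKP,I}. Section 4 proves Theorem \ref{Test}, and Section 5 deduces the factorization.

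Besides standard tools, we use that $T$ is bounded on matrix weighted $L^p$ \cite{G}, and the estimates
\begin{equation}\label{known}
\|[B,T]\|_{L^p(U)\to L^p(W)}+\sup_I\big(m_I\|W^{1/p}(B-m_IB)\U_I^{-1}\|^p\big)^{1/p}\lesssim\|B\|_{\BMO}
\end{equation}
of \cite{IPT}. By \eqref{RH} and H\"older's inequality, \eqref{known} gives
\begin{equation}\label{JN}
m_I\|\W_I(B-m_IB)\U_I^{-1}\|^r\lesssim\|B\|_{\BMO}^r.
\end{equation}
Constants may depend on $d,n,p,r,T$ and the A${}_p$ characteristics. We write $c_I$ and $\ell(I)$ for the center and side length of $I$, and $\mathcal M$ for the maximal operator.

\section{A test function for one cube}

This section is scalar and unweighted. Fix a large integer $N$, on which the implied constants may depend. For a cube $Q$ let
\[
Z_Q=\partial Q\cup\{c_Q\},\qquad \vartheta_Q(x)=(1+|x-c_Q|/\ell(Q))^{-N}.
\]
If $t$ is a negative power of $2$, let $\mathscr C_t(Q)$ be the family of dyadic subcubes of $Q$ of side $t\ell(Q)$ whose closures meet $Z_Q$.

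\begin{proposition}\label{Cube}
Let $\mu$ be large and $t\ge e^{-\mu}$. For every cube $Q$ there is a real $g_Q\in C_c^\infty(Q)$ with
\begin{equation}\label{size}
|g_Q|+|Tg_Q|\lesssim\chi_Q+\mu^{-N}\vartheta_Q
\end{equation}
and the following property. If $b\in L^r(Q)$, and $\psi\in L^r$ has compact support and vanishes on $Q$, then
\begin{multline}\label{cube}
\int_Q|b-m_Qb|^r\lesssim\mu^r\int_Q\big|[b,T]g_Q+T\psi\big|^r+\mu^{-Nr}\int|\vartheta_Q\psi|^r\\
+\mu^r\sum_{I\in\mathscr C_t(Q)}\inf_c\int_{3I\cap Q}|b-c|^r .
\end{multline}
The implied constants do not depend on $\mu$, $t$ or $Q$.
\end{proposition}

We need two lemmas. For $(\gamma,F)\in\R\times\R^M$ put $\sigma(\xi)=F-\m(\xi)\gamma$. Since $|\operatorname{Im}\m|\gtrsim1$, we have $|\sigma(\xi)|\gtrsim|\gamma|+|F|$. When $(\gamma,F)\ne0$, let $P(\xi)$ be the orthogonal projection of $\C^M$ onto $\sigma(\xi)^\perp$.

\begin{lemma}\label{Dir}
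There are finitely many pairwise nonparallel unit vectors $\nu_i$ such that $\sum_i|P(\nu_i)D\m(\nu_i)v|^2\gtrsim|v|^2$ for all $v\in\Rd$ and all $(\gamma,F)\ne0$.
\end{lemma}

\begin{proof}
The quantity $|P(\xi)D\m(\xi)v|$ is even in $\xi$. By compactness it is therefore enough to rule out that, for some $(\gamma,F)\neq0$ and $v\ne0$, we have $D\m(\xi)v\in\C\sigma(\xi)$ for all $\xi$.

If $\gamma\ne0$, this means that $\C\sigma(\xi)$ is constant along every line parallel to $v$ that misses the origin. Going to infinity along the line gives $\C\sigma(\xi)=\C\sigma(v)$. If $\gamma=0$, the same argument gives $\m(\xi)-\m(v)\in\C F$. In both cases the range of $\m$ lies in a complex affine line. Hence all the vectors $2i\operatorname{Im}\m(\xi)=\m(\xi)-\m(-\xi)$ are proportional, and $\operatorname{Im}\m(\xi)=c(\xi)z$ with $z\in\R^M$ fixed. The real function $c$ is continuous, odd and nowhere zero on the sphere. This is impossible when $d\ge2$.
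\end{proof}

For the next lemma write $B_\rho=B(0,\rho)$ and $s=d+4$. Let $g_0$ and $F_0$ be real and smooth on $B_5$, with values in $\R$ and $\R^M$. Assume that $|g_0|+|F_0|\gtrsim1$ and that each derivative is bounded by a fixed constant. For $K\ge1$ let
\begin{equation}\label{waves}
w(y)=\sum_{i}\sum_{|j|\le3}a_j(y)\cos(2^j\varsigma K\nu_i\cdot y+\theta_{ij}).
\end{equation}
Here $\varsigma\approx1$, the $a_j\in C_c^\infty(B_7)$ are real with bounded derivatives, and $a_0=1$ on $B_5$. For $b$ supported in $B_5$ define
\[
L_0b=bF_0-T(bg_0),\qquad L_1b=[b,T]w,\qquad L=L_0+K^{-1}L_1.
\]

\begin{lemma}\label{Local}
Let $b\in L^r(B_5)$ be real, and suppose that $Lb=u+v$ on $B_4$. Put $\|u\|=\|u\|_{L^r(B_4)}$ and $\N=\|b\|_r+\|v\|_{H^s(B_4)}$. Then, uniformly in $K$,
\[
\inf_c\|b-c\|_{L^r(B_1)}\lesssim K^3\|u\|+K^{-1/2}\N .
\]
\end{lemma}

\begin{proof}
We have $|\m(\xi+\zeta)-\m(\xi)-D\m(\xi)\zeta|\lesssim|\zeta|^2/|\xi|^2$. So for $|\xi|\approx K$,
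\begin{equation}\label{expand}
T(\beta e^{i\xi\cdot y})=\big(\m(\xi)\beta-iD\m(\xi)\nabla\beta\big)e^{i\xi\cdot y}+O(K^{-2}\|\beta\|_{H^{s-1}}).
\end{equation}
In particular $Tw$ is bounded, and
\begin{equation}\label{comm}
[\beta,T](a_je^{i\xi\cdot y})=ia_j\,D\m(\xi)\nabla\beta\,e^{i\xi\cdot y}+O(K^{-2}\|\beta\|_{H^s}),
\end{equation}
where $|D\m(\xi)|\lesssim K^{-1}$.

Locally, $L_0$ is a classical pseudodifferential operator of order zero whose principal symbol $\sigma(y,\xi)=F_0(y)-\m(\xi)g_0(y)$ is bounded away from zero. It therefore has a local left parametrix of order zero, which is bounded on $L^r$ and on $H^s$ (see \cite{T}). This gives the following principle. If $L_0b=u'+v'$ on a ball, then on any fixed smaller concentric ball $b=e+\beta$ with
\[
\|e\|_r\lesssim\|u'\|_r,\qquad\|\beta\|_{H^s}\lesssim\|v'\|_{H^s}+\|b\|_r .
\]
Taking real parts, we may assume that $e$ and $\beta$ are real.

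Since $\|L_1b\|_r\lesssim\N$, the principle gives $b=e_1+\beta_1$ on $B_3$, with $\|e_1\|_r\lesssim\|u\|+K^{-1}\N$ and $\|\beta_1\|_{H^s}\lesssim\N$. Take $\eta\in C_c^\infty(B_3)$ equal to $1$ on $B_{2.9}$. By \eqref{comm},
\[
\|L_1(\eta b)\|_{L^r(B_3)}\lesssim\|u\|+K^{-1}\N.
\]
On $B_{2.5}$ the function $L_1((1-\eta)b)=-T((1-\eta)bw)$ has $H^s$ norm $O(\N)$. A second use of the principle now gives $b=e+\beta$ on $B_2$, with
\[
\|e\|_r\lesssim\|u\|+K^{-2}\N,\qquad\|\beta\|_{H^s}\lesssim\N .
\]

Next take $\eta\in C_c^\infty(B_2)$ equal to $1$ on $B_{1.9}$. On $B_{1.5}$ we have
\begin{equation}\label{three}
K^{-1}L_1(\eta\beta)=u-L(\eta e)+\tilde v,\qquad\|\tilde v\|_{H^s}\lesssim\N,
\end{equation}
where $\tilde v=v-L_0(\eta\beta)-L((1-\eta)b)$. Fix $i$, and let $0\le\tilde\eta\in C_c^\infty(B_{1.5})$ equal $1$ on $B_1$. Put
\[
\xi=\varsigma K\nu_i,\qquad a=\tilde\eta\,\overline{P(\nu_i)D\m(\nu_i)\nabla\beta},\qquad h=ae^{-i\xi\cdot y},
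\]
where $P$ is formed from $(g_0(y),F_0(y))$. Then $\|a\|_{H^{s-1}}\lesssim\N$, and $a\cdot\sigma(y,\xi)=0$ for the bilinear dot product.

We integrate \eqref{three} against $h$. By \eqref{expand}, the transpose of $L$ sends $h$ to $(a\cdot\sigma)e^{-i\xi\cdot y}+O(K^{-1}\N)=O(K^{-1}\N)$. Three integrations by parts give $\int\tilde v\cdot h=O(K^{-3}\N^2)$. The right side thus contributes $O(\N\|u\|+K^{-3}\N^2)$.

On the left side use \eqref{comm}. All frequencies in \eqref{waves} other than $\xi$ are at distance $\gtrsim K$ from $\xi$, so they contribute $O(K^{-3}\N^2)$. The frequency $\xi$ contributes, up to the same error and a factor of modulus comparable to $1$,
\[
K^{-2}\int\tilde\eta\,|P(\nu_i)D\m(\nu_i)\nabla\beta|^2 .
\]
Summing over $i$ and using Lemma \ref{Dir}, we get $\|\nabla\beta\|_{L^2(B_1)}^2\lesssim K^2\N\|u\|+K^{-1}\N^2$. The Poincar\'e inequality and the bound for $e$ finish the proof.
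\end{proof}

\begin{proof}[Proof of Proposition \ref{Cube}]
We may take $Q=(-1,1)^d$ and $b,\psi$ real. Write $Z=Z_Q$.

\smallskip
\emph{Step 1: the function.} Let $\delta\approx\dist(\cdot,Z)$ be a regularized distance on $Q\setminus Z$, so that $|\partial^\alpha\delta|\lesssim\delta^{1-|\alpha|}$. Put
\[
\varphi(x)=\log|x|-\sum_{l=1}^d\log(1-x_l^2).
\]
Then $|\partial^\alpha\varphi|\lesssim\delta^{-|\alpha|}$ for $\alpha\ne0$. Since $\partial_l\varphi=x_l(|x|^{-2}+2(1-x_l^2)^{-1})$, we also have $|\nabla\varphi|\approx\delta^{-1}$. Take $\eta\in C_c^\infty(\frac14,4)$ equal to $1$ on $[\frac12,2]$. Take a smooth $\zeta$ that vanishes near $0$ and equals $1$ on $[c_0,\infty)$, where $c_0$ is so small that $\zeta(\delta/t)=1$ when $\dist(\cdot,Z)\ge t/2$. For a large constant $K$, to be chosen independently of $\mu$, set
\[
g=\chi_Q\,\zeta(\delta/t)\Big(\cos\mu\varphi+K^{-1}\sum_i\sum_{j\in\Z}\eta(2^j\delta)\cos(2^j\mu K\nu_i\cdot x)\Big).
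\]

Recall the standard asymptotic formula for pseudodifferential operators \cite[Ch.~VIII]{T}. Let $a$ be supported in $B_1$, let $a$ and a real phase $\phi$ have bounded derivatives, and let $|\nabla\phi|\gtrsim1$ on $B_2$. Then for $\omega\ge1$ and any $N'$,
\[
T(ae^{i\omega\phi})(x)=\begin{cases}\m(\nabla\phi(x))a(x)e^{i\omega\phi(x)}+O(\omega^{-1}),&x\in B_2,\\ O(\omega^{-N'}|x|^{-d}),&x\notin B_2.\end{cases}
\]
Apply this, after rescaling, to the pieces of $g$ in a Whitney partition of unity of $Q\setminus Z$. The errors of the second kind add up to at most a constant times
\[
\mu^{-N'}\int_{Q\cap\{\delta\gtrsim t\}}\frac{dy}{(\delta(y)+|x-y|)^{d}}\lesssim\mu^{-N'}\log(2/t)\lesssim\mu^{1-N'}.
\]
Hence $|g|+|Tg|\lesssim1$, we have $|Tg|\lesssim\mu^{-2N}$ off $Q$, and
\begin{equation}\label{model}
(g,Tg)=\operatorname{Re}\big[(1,\m(\nabla\varphi))e^{i\mu\varphi}\big]+O(K^{-1}+\mu^{-1})\quad\text{where }\zeta(\delta/t)=1.
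\end{equation}
The main term in \eqref{model} has length $\gtrsim1$ by \eqref{Uch}.

Integration by parts shows that the moments of $g$ of order at most $2N$ are $O(\mu^{-2N})$. We make them vanish by subtracting a combination of fixed real functions in $C_c^\infty(Q)$ with coefficients $O(\mu^{-2N})$, and we call the result $g=g_Q$. The preceding estimates persist, and now also $|Tg(x)|\lesssim(1+|x|)^{-2N}$. Taking the geometric mean of the two bounds off $Q$ gives \eqref{size}.

\smallskip
\emph{Step 2: chaining.} Write $\osc(b;E)=(m_E|b-m_Eb|^r)^{1/r}$, and let
\[
\rho(x)=\delta(x)/\mu,\qquad E_x=B(x,\rho(x)),\qquad o(x)=\osc(b;E_x).
\]
By Fubini's theorem $o\in L^r(Q)$. We claim that, with $c>0$ a small constant,
\begin{align}
\osc(b;2^iE_x)&\lesssim2^i\big(m_{2^{i+1}E_x}o^r\big)^{1/r}\qquad(1\le2^i\le c\mu),\label{ch1}\\
\|b-m_Qb\|_{L^r(Q)}&\lesssim\mu\|o\|_{L^r(Q)}.\label{ch2}
\end{align}
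Indeed, take a partition of unity $\{\eta_l\}$ subordinate to boundedly overlapping balls $\frac1{10}E_{x_l}$, and put $b^\sharp=\sum_l\eta_l\,m_{\frac1{10}E_{x_l}}b$. Then $|\nabla b^\sharp|\lesssim o/\rho$, and the mean of $|b-b^\sharp|^r$ over $\frac1{10}E_x$ is $\lesssim o(x)^r$. Now \eqref{ch1} follows from the Poincar\'e inequality on a ball. Likewise \eqref{ch2} follows from the improved Poincar\'e inequality $\inf_c\|b^\sharp-c\|_r\lesssim\|\delta\nabla b^\sharp\|_r$ on the John domain $Q\setminus Z$, see \cite{HS}.

\smallskip
\emph{Step 3: the local estimate.} Let $u=[b,T]g+T\psi$. Fix $x$ with $\dist(x,Z)\ge t$, and rescale $E=E_x$ to $B_1$. Multiplying the double sum in the definition of $g$ by a cutoff that equals $1$ on $B_6$ produces a function $w$ of the form \eqref{waves}. Put $g_0=g-K^{-1}w$ and $F_0=Tg_0$. The function $g_0$ is bounded, and its derivatives are bounded on $B_6$, uniformly in $K$ and $\mu$. Hence the derivatives of $F_0$ are bounded on $B_5$. By \eqref{model}, $|g_0|+|F_0|\approx1$ there once $K$ and $\mu$ are large.

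With $\tilde b=(b-m_Eb)\chi_{5E}$ we have on $4E$
\[
L\tilde b=u+v,\qquad v=T\big((b-m_Eb)g\chi_{(5E)^c}\big)-T\psi .
\]
Let $\pi$ be the Taylor polynomial of $v$ at $x$ of degree $2N-1$. The kernel estimates give, in the rescaled variables,
\[
\|v-\pi\|_{H^s(B_4)}\lesssim\mathcal E(x):=\sum_{i\ge0}2^{-2Ni}\,m_{2^iE}\big(|b-m_Eb|\chi_Q+|\psi|\big).
\]
All norms are equivalent on polynomials of this degree, and $\pi=L\tilde b-u-(v-\pi)$. Therefore $\|v\|_{H^s(B_4)}\lesssim\|u\|+\|\tilde b\|_r+\mathcal E(x)$. Lemma \ref{Local} yields
\begin{equation}\label{pointwise}
o(x)\lesssim K^3(m_{4E_x}|u|^r)^{1/r}+K^{-1/2}\big(\osc(b;8E_x)+\mathcal E(x)\big).
\end{equation}

\emph{Step 4: summation.} In the terms of $\mathcal E(x)$ with $2^i\le c\mu$ the function $\psi$ is absent, and by \eqref{ch1} these terms are $\lesssim2^{(d+1-2N)i}(m_{2^{i+1}E_x}o^r)^{1/r}$. In the other terms $\vartheta_Q^{-1}\lesssim(2^i/\mu)^N$ on $2^iE_x$, so they add up to at most a constant times
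\[
\mu^{-2N}\mathcal M\big(|b-m_Qb|\chi_Q+\vartheta_Q|\psi|\big)(x).
\]
If instead $\dist(x,Z)<t$, then $x$ lies in some $I\in\mathscr C_t(Q)$ and $E_x\subset3I\cap Q$. Let $\mathcal C$ be the last sum in \eqref{cube}. Integrating in $x$, and using Fubini's theorem and \eqref{ch2}, we find
\[
\|o\|_r\lesssim K^3\|u\|_{L^r(Q)}+K^{-1/2}\big(\|o\|_r+\mu^{-2N}\|\vartheta_Q\psi\|_r\big)+\mathcal C^{1/r}.
\]
Fix $K$ so large that the term $K^{-1/2}\|o\|_r$ can be absorbed. Then \eqref{ch2} gives \eqref{cube}.
\end{proof}

\section{A stopping time and matrix amplitudes}

Let $I_i$ and $\lambda_i$ be as in Theorem \ref{Test}. Put
\[
f_0=\sum_i\lambda_i\chi_{3I_i},\qquad v=\big(\mathcal M f_0^{1/2}\big)^{1/2},\qquad\alpha(I)=(m_Iv)^4 .
\]
Then $v^4\ge f_0$ and $\int v^4\lesssim1$, and $v$ is an A${}_1$ weight with dimensional constant \cite{CR}. Let $[I,J]$ be the largest of the numbers $\alpha(I)/\alpha(J)$, $\|\U_I\U_J^{-1}\|$, $\|\W_I\W_J^{-1}\|$ and the three numbers obtained by interchanging $I$ and $J$. We have $[I,J]\lesssim1$ for intersecting cubes of comparable size. Also, for a large constant $C_1$, the maximal dyadic subcubes $J$ of $I$ with $[I,J]>C_1$ cover at most half of $I$. For the reducing operators this is the stopping time of \cite[Section 2]{I}, and for $\alpha$ it follows from the A${}_1$ condition.

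In the rest of the paper $\Delta$ is a large integer. The constants $c,C$ and the implied constants do not depend on $\Delta$, and $c,C$ do not depend on $N$.

\begin{lemma}\label{Family}
There are a real function $\kappa$ on the set of all cubes and families $\Ss_k$, $k\in\Z$, each consisting of disjoint cubes, with the following properties. Here $\Ss=\bigcup_k\Ss_k$.
\begin{itemize}
\item[(a)] If $I\cap J\ne\emptyset$ and $\ell(I)\le\ell(J)$, then
\[
-C\le\kappa(I)-\kappa(J)\le C+C\log\frac{\ell(J)}{\ell(I)},\qquad[I,J]\lesssim2^{C(\kappa(I)-\kappa(J))}.
\]
\item[(b)] If $Q\in\Ss_k$, then $|\kappa(Q)-k\Delta|\le C$. Every cube $I$ lies in some $R\in\Ss$ with $\kappa(R)\ge\kappa(I)-C\Delta$.
\item[(c)] $\sum_{Q\in\Ss_k}\chi_{2^iQ}\lesssim2^{Ci}$ for all $k$ and all $i\ge0$.
\item[(d)] $\sum_{R\in\Ss}\alpha(R)|R|\lesssim1$. For each cube $R$ there is $\Theta_R\ge0$ with $m_R2^{c\Theta_R}\lesssim1$ and $\kappa(I)-\kappa(R)\le\Theta_R(x)+C$ whenever $x\in I\subset R$.
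\item[(e)] If $Q\in\Ss$ and $I\in\mathscr C_t(Q)$, then $\kappa(3I)\ge\kappa(Q)+c\log(1/t)-C$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $n_0=3^d$ dyadic grids $\D^k$, indexed by $k$ modulo $n_0$, such that every cube $I$ lies in a cube of one of them of side at most $6\ell(I)$. We first consider only cubes of side at most a large power of two $\ell_0$. Let $\mathscr P\subset\D^0$ consist of the cubes of side $\ell_0$ and all generations of their stopping cubes for the rule $[I,J]>C_1$.

We define $\Ss$ together with a set $\A$ of grid cubes. Put
\[
\theta_A(x)=\Big(1+\frac{|x-c_A|}{\ell(A)}\Big)^{-d-1},\qquad\kappa(x,\ell)=\sum_{A\in\A,\ \ell(A)>\ell}\theta_A(x),
\]
and $\kappa(I)=\kappa(c_I,\ell(I))$. For $k\ge1$, let $\Ss_k$ consist of the maximal $Q\in\D^k$ with $\kappa(Q)\ge k\Delta$. Let $\A$ consist of $\mathscr P$, of $\Ss$, and of all the families $\mathscr C_t(Q)$ with $Q\in\Ss$. This is a legitimate recursion from large to small scales, since $\kappa(Q)$ only involves cubes larger than $Q$.

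The cubes of any one size contribute $O(1)$ to $\kappa$, and $|\kappa(x,\ell)-\kappa(y,\ell)|\lesssim|x-y|/\ell$. This gives the first part of (a). If $x\in I\cap J$, the number of cubes of $\mathscr P$ that contain $x$ and have side in $(\ell(I),\ell(J)]$ is $\lesssim\kappa(x,\ell(I))-\kappa(x,\ell(J))$. This gives the second part. Property (e) holds because each dyadic ancestor $A\subset Q$ of $I$ belongs to $\A$ and has $\theta_A(c_I)\gtrsim1$.

The first part of (b) follows from maximality. For the second, enlarge $I$ to a comparable cube $I'\in\D^j$, and take the largest $k\equiv j$ with $k\Delta\le\kappa(I')$. Then $I'$ lies in a member of $\Ss_k$, provided $k\ge1$. For fixed $I$ this proviso holds when $\ell_0$ is large. Indeed $\alpha(J)\lesssim|J|^{-1}$, so (a) forces $\kappa(I)\to\infty$ as $\ell_0\to\infty$. The same two facts bound the size of the resulting cube $R$ independently of $\ell_0$.

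For (c), suppose that $x\in2^iQ$ for $\nu$ cubes $Q\in\Ss_k$, whose sides range from $\ell_1$ to $\ell_2$. Both $\kappa(x,\ell_1/2)$ and $\kappa(x,\ell_2)$ equal $k\Delta+O(1+i)$, while their difference is $\gtrsim\nu2^{-i(d+1)}$. Hence $\nu\lesssim2^{Ci}$.

For (d), fix $\ell>0$. Let $c_{\Ss}$ be the finite supremum over cubes $I$ of $|I|^{-1}\sum|Q|$, where the sum is over $Q\in\Ss$ with $Q\subset I$ and $\ell(Q)>\ell$. Define $c_{\A}$ in the same way. We claim that $c_{\A}\lesssim1+c_{\Ss}$. Indeed, $\mathscr P$ is a Carleson family, and the cubes of $\A$ generated by one $Q\in\Ss$ have total measure $\lesssim|Q|$. The cubes in $I$ generated by cubes $Q$ with $\ell(Q)>2\ell(I)$ all touch one of boundedly many grid hyperplanes, so their total measure is $\lesssim|I|$. This proves the claim. Summing the integrals of $\theta_A$ over translates of $I$, we also get
\begin{equation}\label{incr}
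m_I\big(\kappa(\cdot,\ell)-\kappa(\cdot,\ell(I))\big)\lesssim1+c_{\A}\qquad(\ell\le\ell(I)).
\end{equation}
The cubes of $\Ss$ through a point $x$ lie in different families $\Ss_k$. By (b), at most $C+(\kappa(x,\ell)-\kappa(x,\ell(I)))/\Delta$ of them lie in $I$ and have side greater than $\ell$. Therefore
\[
c_{\Ss}\lesssim1+c_{\A}/\Delta\lesssim1+c_{\Ss}/\Delta .
\]
For large $\Delta$ it follows that $c_{\Ss}+c_{\A}\lesssim1$, uniformly in $\ell$. The Carleson embedding theorem gives $\sum_{\Ss}\alpha(R)|R|\lesssim\int v^4\lesssim1$. Now let
\[
\Theta_R=\sum_{A\in\A,\ \ell(A)\le\ell(R)}\theta_A.
\]
By \eqref{incr}, $m_I\Theta_I\lesssim1$ for all $I$. Moreover $\Theta_R-\Theta_I$ has oscillation $O(1)$ on $I\subset R$. So $\Theta_R$ has bounded mean and bounded mean oscillation on $R$, and the John--Nirenberg inequality completes (d).

Finally let $\ell_0\to\infty$. Subtract a multiple of $n_0\Delta$ from $\kappa$, and shift the indices $k$ accordingly, so that $\kappa$ of the unit cube stays in $[0,n_0\Delta)$. There are countably many grid cubes, so along a subsequence this value converges and each cube's membership in $\A$ and in each $\Ss_k$ stabilizes. The differences $\kappa(I)-\kappa(J)$ are uniformly convergent sums, so $\kappa$ converges on every cube. Properties (a)--(e) pass to the limit, with $\Theta_R$ defined by the limiting family $\A$.
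\end{proof}

Fix a small $a\in(0,1)$, depending only on $p$, $q$, $\epsilon$ and the constant $c$ in (d), and put $\Lambda=2^{a\Delta}$. Using John's ellipsoid, choose for each cube $I$ positive matrices $\Gamma_I$ and $\Omega_I$ with
\begin{align*}
|\Gamma_Ie|&\approx\sup_{\tau\ge1}\,2^{a(\kappa(I)-\kappa(\tau I))}\alpha(\tau I)^{1/p}\,|\U_{\tau I}^{-1}e|,\\
|\Omega_Ie|&\approx\sup_{\tau\ge1}\,2^{a(\kappa(I)-\kappa(\tau I))}\alpha(\tau I)^{1/q}\,|\W_{\tau I}e| .
\end{align*}

\begin{lemma}\label{Amp}
These suprema are finite. If $I\cap J\neq\emptyset$ and $\ell(I)\le\ell(J)$, then
\begin{equation}\label{mono}
2^{a(\kappa(I)-\kappa(J))}|\Gamma_Je|\lesssim|\Gamma_Ie|\lesssim2^{C(\kappa(I)-\kappa(J))}|\Gamma_Je|,
\end{equation}
and the same holds for $\Omega$. If $P\in\Ss_j$, $Q\in\Ss_k$, $j\le k$ and $2^iP\cap2^iQ\ne\emptyset$, then
\begin{equation}\label{gap}
\|\Gamma_Q^{-1}\Gamma_P\|+\|\Omega_P\Omega_Q^{-1}\|\lesssim2^{Ci}\Lambda^{j-k}.
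\end{equation}
Furthermore,
\begin{equation}\label{cost}
\Big\|\sum_{Q\in\Ss}\chi_Q\|U^{1/p}\Gamma_Q\|\Big\|_p+\Big\|\sum_{Q\in\Ss}\chi_Q\|\Omega_QW^{-1/p}\|\Big\|_q\lesssim2^{C\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
We treat $\Gamma$; the proof for $\Omega$ is the same, with $q$ and the second term of \eqref{RH}. Let
\[
S(x)=\sup_{x\in R\in\Ss}2^{a\Theta_R(x)}\alpha(R)^{1/p}\|U^{1/p}(x)\U_R^{-1}\|.
\]
Bound $S^p$ by the corresponding sum over $R$. If $a$ is small, H\"older's inequality, \eqref{RH} and (d) give $\int S^p\lesssim\sum_R\alpha(R)|R|\lesssim1$. Apply (b) to each cube $\tau I$, and use (a) and (d). This shows that the suprema are finite, and that
\begin{equation}\label{byS}
\|U^{1/p}(x)\Gamma_I\|\lesssim2^{C\Delta}S(x)\qquad\text{for a.e. }x\in I.
\end{equation}

In the supremum defining $\Gamma_I$, the part with $\tau\ge\ell(J)/\ell(I)$ is comparable to $2^{a(\kappa(I)-\kappa(J))}|\Gamma_Je|$. By (a), the remaining part is at most a constant times $2^{C(\kappa(I)-\kappa(J))}|\Gamma_Je|$. This proves \eqref{mono}.

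It follows that for any two intersecting cubes, $\|\Gamma_J\Gamma_I^{-1}\|\lesssim2^{az+C\max(z,0)}$, where $z=\kappa(J)-\kappa(I)$. Apply this along the chain $P,2^iP,2^iQ,Q$. The three values of $z$ are $O(1+i)$, $(j-k)\Delta+O(1+i)$ and $O(1+i)$, which gives \eqref{gap}.

By \eqref{gap}, a finite sum of terms $\|U^{1/p}(x)\Gamma_Q\|$ with $x\in Q$ is bounded by a constant times the term with the largest index $k$. So \eqref{cost} follows from \eqref{byS}.
\end{proof}

\section{Two weight lower bounds with one test function}

We now prove Theorem \ref{Test}. Put $\mu=\Lambda^{1/2}$ and $t=2^{-C'\Delta}$. By (b) and (e), the integer $C'$ can be fixed so that, for large $\Delta$,
\begin{equation}\label{collar}
\text{if $Q\in\Ss_k$ and $I\in\mathscr C_t(Q)$, then $3I\subset R$ for some $R\in\Ss_j$, $j>k$.}
\end{equation}
Also $t\ge e^{-\mu}$ for large $\Delta$. With $g_Q$ as in Proposition \ref{Cube}, define
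\[
G=\sum_{Q\in\Ss}g_Q\Gamma_Q .
\]
By \eqref{cost} the series converges in $L^p(U)$, and $\|G\|_{L^p(U)}\lesssim2^{C\Delta}$. Fix $B\in\BMO$ and write
\[
u=[B,T]G,\qquad\beta_Q=(B-m_QB)\Gamma_Q,\qquad X=\sum_{Q\in\Ss}\int_Q\|\Omega_Q\beta_Q\|^r .
\]
By \eqref{JN},
\[
X\lesssim\|B\|^r_{\BMO}\sum_Q|Q|\,\|\Omega_Q\W_Q^{-1}\|^r\|\U_Q\Gamma_Q\|^r.
\]
Here $\|\U_Q\Gamma_Q\|^p\lesssim m_Q\|U^{1/p}\Gamma_Q\|^p$ and $\|\Omega_Q\W_Q^{-1}\|^q\lesssim m_Q\|\Omega_QW^{-1/p}\|^q$. Since $\frac rp+\frac rq=1$, H\"older's inequality and \eqref{cost} show that $X<\infty$.

\begin{lemma}\label{Tail}
For $i\ge0$ we have $\sum_{Q\in\Ss}\int_{2^iQ}\|\Omega_Q\beta_Q\|^r\lesssim2^{C(\Delta+i)}X$.
\end{lemma}

\begin{proof}
By (a) and (b), each $2^iQ$ lies in a cube $R(Q)\in\Ss$ with $-C\le\kappa(Q)-\kappa(R(Q))\le C(\Delta+i)$. Write $R=R(Q)$. Replacing $m_QB$ by $m_RB$ costs a factor $O(2^{id})$, so \eqref{mono} gives
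\[
\int_{2^iQ}\|\Omega_Q\beta_Q\|^r\lesssim2^{C(\Delta+i)}\int_{2^iQ}\|\Omega_R\beta_R\|^r .
\]
The cubes $Q$ with a given $R(Q)$ belong to $O(1+i)$ of the families $\Ss_k$. Now sum, using (c).
\end{proof}

Put
\[
f_{j,i}=\sum_{P\in\Ss_j}\chi_{2^iP}\|\Omega_P\beta_P\|,\qquad F_{k,i}=\sum_{j>k}\Lambda^{k-j}f_{j,i}.
\]
Young's inequality in the index $k$, together with (c) and Lemma \ref{Tail}, gives
\begin{equation}\label{Young}
\sum_k\int F_{k,0}^r\lesssim\Lambda^{-r}X,\qquad\sum_k\int F_{k,i}^r\lesssim2^{C(\Delta+i)}X .
\end{equation}

\begin{lemma}\label{Key}
If $N$ and then $\Delta$ are chosen large enough, then
\[
X\lesssim\mu^r\sum_{Q\in\Ss}\int_Q\|\Omega_Qu\|^r.
\]
\end{lemma}

\begin{proof}
Fix $Q\in\Ss_k$. For the moment replace $G$ by a finite partial sum that contains $g_Q\Gamma_Q$. Let $G'$ be the sum of its terms with $P\in\Ss_j$, $j\le k$ and $P\ne Q$. Let $\sum'$ denote summation over its terms with $j>k$. Put
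\[
Y=(B-m_QB)G'+{\sum}'\beta_Pg_P,\qquad Y'=(B-m_QB)TG'+{\sum}'\beta_PTg_P .
\]
Constant matrices commute with $T$, so $u=[B\Gamma_Q,T]g_Q+Y'-TY$. That is,
\begin{equation}\label{identity}
[B\Gamma_Q,T]g_Q-T(\chi_{Q^c}Y)=u-Y'+T(\chi_QY).
\end{equation}

The cubes of $\Ss_k$ are disjoint, and $\vartheta_P\lesssim\sum_i2^{-Ni}\chi_{2^iP}$. Hence \eqref{size}, \eqref{gap} and (c) show that, on $Q$,
\[
\|\Gamma_Q^{-1}G'\|+\|\Gamma_Q^{-1}TG'\|\lesssim\Lambda^{-1}+\mu^{-N}\sum_{j\le k}\sum_{i\ge0}2^{(C-N)i}\Lambda^{j-k}\lesssim\Lambda^{-1}.
\]
On $2^iQ$ they give $\|\Gamma_Q^{-1}G'\|\lesssim2^{Ci}$. Using \eqref{gap} for $\Omega$ in the sums $\sum'$, we obtain
\begin{align}
\|\Omega_QY\|+\|\Omega_QY'\|&\lesssim\frac{\|\Omega_Q\beta_Q\|}{\Lambda}+F_{k,0}+\mu^{-N}\sum_{i\ge0}2^{(C-N)i}F_{k,i}&&\text{on }Q,\label{inQ}\\
\|\Omega_QY\|&\lesssim2^{Ci}\big(\|\Omega_Q\beta_Q\|+F_{k,0}\big)&&\text{on }2^iQ.\label{outQ}
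\end{align}

Apply \eqref{cube} to the entries of $b=\Omega_QB\Gamma_Q$ and $\psi=-\chi_{Q^c}\Omega_QY$. For $I\in\mathscr C_t(Q)$ take $R$ from \eqref{collar} and use the constant $\Omega_Q(m_RB)\Gamma_Q$. By \eqref{gap}, $b$ differs from this constant by $O(F_{k,0})$ on $3I\cap Q$. So the last sum in \eqref{cube} is $\lesssim\int_QF_{k,0}^r$. Combining this with \eqref{identity}, \eqref{inQ}, \eqref{outQ} and the boundedness of $T$ on $L^r$, we get
\begin{align*}
\int_Q\|\Omega_Q\beta_Q\|^r\lesssim{}&\mu^r\int_Q\Big(\|\Omega_Qu\|^r+\Lambda^{-r}\|\Omega_Q\beta_Q\|^r+F_{k,0}^r\Big)\\
&+\mu^{r-Nr}\sum_{i\ge0}2^{(C-N)i}\Big(\int_QF_{k,i}^r+\int_{2^iQ}\big(\|\Omega_Q\beta_Q\|^r+F_{k,0}^r\big)\Big).
\end{align*}
Only $u$ depends on the partial sum. By \eqref{known} it converges in $L^p(W)$, and hence in $L^r(Q)$, so the inequality holds for $G$ itself.

Now sum over $Q\in\Ss_k$ and over $k$. By \eqref{Young}, Lemma \ref{Tail} and (c), if $N$ is large then
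\[
X\lesssim\mu^r\sum_{Q\in\Ss}\int_Q\|\Omega_Qu\|^r+\big(\mu^r\Lambda^{-r}+\mu^{r-Nr}2^{C\Delta}\big)X .
\]
Recall that $\mu=\Lambda^{1/2}=2^{a\Delta/2}$, and that $a$ and $C$ do not depend on $N$. Fix $N$ with $(N-1)a>2C$. The last bracket then tends to zero as $\Delta\to\infty$. Since $X<\infty$, the last term can be absorbed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Test}]
Fix $N$ and $\Delta$ as in Lemma \ref{Key}; from now on constants may depend on them. Then $\|G\|_{L^p(U)}\lesssim1$. By H\"older's inequality and \eqref{cost},
\[
X\lesssim\int\|W^{1/p}u\|^r\Big(\sum_{Q\in\Ss}\chi_Q\|\Omega_QW^{-1/p}\|\Big)^r\lesssim\|u\|_{L^p(W)}^r .
\]
By (a) and (b), each $I_i$ lies in some $R_i\in\Ss$ with $[I_i,R_i]\lesssim1$. We claim that
\[
\sum_{i:\,R_i=R}\lambda_i\chi_{I_i}\lesssim\alpha(R).
\]
Indeed, take finitely many of these cubes through one point, and let $I$ be the smallest. Then $I\subset3I_i$ for each of them, so the sum of their coefficients is at most $\inf_If_0\le\alpha(I)\lesssim\alpha(R)$. It follows that
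\[
\sum_i\lambda_i\int_{I_i}\|\W_{I_i}(B-m_{I_i}B)\U_{I_i}^{-1}\|^r\lesssim\sum_{R\in\Ss}\alpha(R)\int_R\|\W_R(B-m_RB)\U_R^{-1}\|^r .
\]
Taking $\tau=1$ in the definitions of $\Gamma_R$ and $\Omega_R$, and using $\frac rp+\frac rq=1$, we see that the right side is $\lesssim X$.
\end{proof}

\section{Completion of the proofs}

\begin{proof}[Proof of Theorem \ref{Main}]
Write $\langle B,\Phi\rangle=\int\tr(B\Phi^*)$. Let $\Phi=\sum\lambda_ia_i$ with $\sum\lambda_i|I_i|=1$, and take $G$ from Theorem \ref{Test}. Let $\mathcal B$ be the space of all $B=W^{-1/p}EU^{1/p}$ with $E$ a bounded matrix function. Such a $B$ multiplies $L^p(U)$ into $L^p(W)$, and it lies in $\BMO$ by \eqref{RH}. The cancellation of the atoms, H\"older's inequality and Theorem \ref{Test} give
\[
|\langle B,\Phi\rangle|\lesssim\Big(\sum_i\lambda_i\int_{I_i}\|\W_{I_i}(B-m_{I_i}B)\U_{I_i}^{-1}\|^r\Big)^{1/r}\lesssim\|[B,T]G\|_{L^p(W)}
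\]
for $B\in\mathcal B$. Hence $[B,T]G\mapsto\langle B,\Phi\rangle$ is a well defined bounded functional on a subspace of $L^p(W)^M$. By the Hahn--Banach theorem there is $H=(H_l)$ with $\|H\|_{L^{p'}(W^{1-p'})}\lesssim1$ and
\[
\langle B,\Phi\rangle=\sum_l\langle[B,T_l]G,H_l\rangle=\langle B,\Pi(G,H)\rangle\qquad(B\in\mathcal B).
\]
So the integrable function $W^{-1/p}(\Phi-\Pi(G,H))U^{1/p}$ annihilates every bounded $E$. Therefore $\Phi=\Pi(G,H)$ almost everywhere.

Conversely, suppose first that $G$ and $H$ are bounded with compact support. Then $\Pi(G,H)$ has compact support and integral zero, and it lies in $L^{r'}$. It is thus a multiple of an atom. On such functions, a functional of norm one on $\Hone$ is represented by some $B\in L^r_{\mathrm{loc}}$ with $\|B\|_{\BMO}\lesssim1$, by the duality of $L^r$ and $L^{r'}$ on each cube. Hence \eqref{known} gives
\[
\|\Pi(G,H)\|_{\Hone}\lesssim\|G\|_{L^p(U)}\|H\|_{L^{p'}(W^{1-p'})}.
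\]
The general case follows by density, because $\Hone$ is complete and $\Pi$ is continuous for the norm $\|W^{-1/p}\Phi U^{1/p}\|_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Riesz}]
Take $n=1$, $U=W=1$ and $\m(\xi)=-i\xi/|\xi|$ in Theorem \ref{Main}. The function $G$ is real, and $R_j^*=-R_j$.
\end{proof}

The factor $G$ depends only on the cubes and coefficients of an atomic decomposition. By pooling decompositions with summable weights, one sees that any countable subset of $\Hone$ can be factored with a common $G$.

We end by noting what the method leaves open. It uses that the system $b\mapsto[b,T]g$ is both elliptic and overdetermined. It therefore does not decide whether every $f\in H^1(\Rd)$, $d\ge2$, equals $gR_1h+hR_1g$ for one fixed Riesz transform, and it does not cover the matrix weighted problem when $d=1$.

\end{document}
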